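\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\bd}{\mathbf d}
\newcommand{\bi}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks[1]

\begin{document}

\title[Cubic fractional Schr\"odinger equation down to scaling]{A priori bounds and generic well-posedness\\ down to the scaling exponent for the\\ cubic fractional Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We treat the defocusing cubic fractional Schr\"odinger equation on the line, with L\'evy index $1<\al<2$, below the exponent $\frac{2-\al}4$ at which the contraction argument stops. We prove a priori bounds and existence of solutions in $H^s$ for all $s\ge s_c=\frac{1-\al}2$, the scaling exponent included. The solutions are global for all data if $s>s_c$, and for small data in $\dot H^{s_c}$. The global smooth flow extends continuously to a dense $G_\delta$ subset of $H^s$ if and only if $s\ge s_c$. The proof combines interaction Morawetz estimates with a gauge transform that controls the transfer of mass from high to low frequencies.
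\end{abstract}

\maketitle

\section{Introduction}

This paper is about rough solutions of the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{array}{l}
i\partial_tu=(-\Delta)^{\al/2}u+|u|^2u,\\
u(0,\cdot)=\phi\in H^s(\R),
\end{array}\right.
\end{equation}
where $1<\al<2$. The equation comes from fractional quantum mechanics \cite{la}, and it is the continuum limit of lattices with long-range coupling \cite{kls}. It is invariant under $u\mapsto\lambda^{\al/2}u(\lambda^\al t,\lambda x)$, which preserves the norm of $\dot H^{s_c}$ for
\[
s_c=\frac{1-\al}2\in\Big(-\frac12,0\Big).
\]
Mass and energy control the norm of the algebra $H^{\al/2}$. So each $\phi\in H^\infty=\bigcap_sH^s$ has a unique solution $\Phi(\phi)\in C^\infty(\R;H^\infty)$, which we call a smooth solution. We ask for which $s$ the flow $\Phi$ can be controlled in $H^s$ and extended to rough data.

\subsubsection*{Well-posedness}
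Cho, Hwang, Kwon and Lee \cite{chkl} proved that \eqref{eq} is locally well-posed for $s\ge\frac{2-\al}4$. They also showed that their trilinear estimate is false below this exponent, and that the flow is not locally uniformly continuous in a range of $s$ which contains $0$. This invalidated the $L^2$ theory proposed in \cite{gh}. On the circle, global well-posedness for $s\ge\frac{2-\al}4$ is proved in \cite{ms}. For the stronger dispersion $\al>2$, see \cite{bllz}.

In the other direction, Choffrut and Pocovnicu \cite{cp} proved norm inflation for $s<s_c$. They pointed out that their method cannot decide the case $s=s_c$ (\cite[Remark 6.1]{cp}). Our first result shows that a priori bounds hold in the whole remaining range.

\begin{thm}\label{main1}
Let $1<\al<2$, $\phi\in H^\infty$ and $u=\Phi(\phi)$.

{\rm(i)} There is $\eta=\eta(\al)>0$ such that, if $N\in2^{\mathbb Z}$ and $\|(N+|D|)^{s_c}\phi\|_{L^2}\le\eta$, then
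\[
\sup_{|t|\le N^{-\al}}\|(N+|D|)^{s_c}u(t)\|_{L^2}\lesssim\|(N+|D|)^{s_c}\phi\|_{L^2}.
\]
In particular, $\sup_{t\in\R}\|u(t)\|_{\dot H^{s_c}}\lesssim\|\phi\|_{\dot H^{s_c}}$ if $\|\phi\|_{\dot H^{s_c}}\le\eta$.

{\rm(ii)} If $s>s_c$, $\theta>0$ and $\|\phi\|_{H^s}\le a$, then
\[
\|u(t)\|_{H^s}\le C(\al,s,\theta,a)(1+|t|)^\theta\qquad\text{for all }t\in\R.
\]
\end{thm}

Every $\phi\in H^{s_c}$ satisfies the smallness condition in (i) when $N$ is large. As is usual at negative regularity, we define rough solutions as limits of smooth ones. Spaces of continuous functions of time carry the topology of uniform convergence on compact sets.

\begin{thm}\label{main2}
Let $s\ge s_c$, and let $\phi_n\in H^\infty$ converge to $\phi$ in $H^s$. There is an open interval $J\ni0$, depending only on $\phi$, such that a subsequence of $\Phi(\phi_n)$ converges in $C(J;H^s_{loc})$ to some $u\in C(J;H^s)$. One can take $J=\R$ if $\phi\in H^r$ for some $r>s_c$, or if $\|\phi\|_{\dot H^{s_c}}$ is small.

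If $\phi\in H^r$ for some $r>s_c/2$, the convergence holds in $C(\R;H^s)$, and
\begin{equation}\label{weak}
i\partial_tu-(-\Delta)^{\al/2}u=\lim_{N\to\infty}|P_{\le N}u|^2P_{\le N}u\quad\text{in the sense of distributions.}
\end{equation}
\end{thm}

Thus every $L^2$ datum has a global solution in $C(\R;L^2)$ with conserved mass. For Baire generic data we also obtain uniqueness and continuous dependence, for all time and without smallness, even in the critical space.

\begin{thm}\label{main3}
Let $s\ge s_c$. There is a dense $G_\delta$ set $\mathcal G\subset H^s$, containing $H^\infty$, such that $\Phi$ extends to a map $\mathcal G\to C(\R;H^s)$ which is continuous for the $H^s$ topology.
\end{thm}

For $s\ge\frac{2-\al}4$, Theorem \ref{main1} and the local theory of \cite{chkl} give $\mathcal G=H^s$. Below that exponent we do not prove uniqueness for every datum. Nor do we prove global existence for every large datum in $H^{s_c}$.

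For $\al=2$, a priori bounds below $L^2$ were first found in \cite{cct,kt1}. Complete integrability later gave bounds for all $s>-\frac12$ \cite{kt2,kvz}, and then well-posedness \cite{hkv}. The endpoint fails in that case, since there is norm inflation in $H^{-1/2}$ \cite{ki,oh}. No integrable structure is known for \eqref{eq}.

We build on the method of Ifrim and Tataru \cite{it1}. They add quartic corrections to frequency localized conservation laws, and insert these laws in the one dimensional interaction Morawetz identities of \cite{cgt,pv}. Lemma \ref{law} and Section 4 below adapt this scheme. In \cite{it4} they reach critical regularity for small data, for a class of dispersion relations and cubic symbols. For the Schr\"odinger dispersion that class has positive critical exponent.

The closest work is that of Ifrim, Martinez and Tataru \cite{imt}. They prove uniform bounds for small data in $H^s$, $s>-\frac12$, for non-integrable cubic equations with $\al=2$. They identify the high--high--medium to low interaction as the main obstruction. They remove it by a normal form whose order tends to infinity as $s$ approaches the scaling exponent.

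The new step here is a scale invariant treatment of that interaction. Waves of frequency $M$ act on slower waves through the potential $2|P_Mu|^2$. We write this potential as the flux in an approximate conservation law, and remove it by a gauge transform built from the corresponding density. Gauges of this kind are familiar for equations with a derivative in the nonlinearity \cite{ho,tao2}. Here the gauge gains a factor $(K/M)^{\al-1}$, where $K$ is the medium frequency. If $K\le M^{3/5}$ this gain is sufficient. If $K>M^{3/5}$, one integration by parts in time completes the estimate.

\subsubsection*{Ill-posedness}
The range of $s$ in Theorems \ref{main1}--\ref{main3} cannot be enlarged.

\begin{thm}\label{ill}
Let $s<s_c$ and $\phi\in H^s$. There are $\phi_n\in H^\infty$ and $t_n\to0$ such that $\phi_n\to\phi$ in $H^s$ and $\|\Phi(\phi_n)(t_n)\|_{H^s}\to\infty$.
\end{thm}

For $\phi=0$ this is due to \cite{cp}, and the passage to general $\phi$ is in the spirit of \cite{oh}. We include a short proof to complete the picture.

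\subsubsection*{Organization of the paper}
Section 2 contains the notation and the approximate conservation laws. The gauge transform is carried out in Section 3, and the bilinear estimates are proved in Section 4. Theorems \ref{main1}--\ref{main3} are deduced in Section 5, and Theorem \ref{ill} is proved in Section 6.

\section{Notations and Preliminaries}

We put $\si=\al-1\in(0,1)$, $D=-i\partial_x$, $\om(\xi)=|\xi|^\al$, $L=i\partial_t-\om(D)$, and
\begin{equation}\label{vel}
v(\xi_1,\xi_2)=\frac{\om(\xi_1)-\om(\xi_2)}{\xi_1-\xi_2}=\int_0^1\om'(\tau\xi_1+(1-\tau)\xi_2)\,d\tau .
\end{equation}
The letters $K,M,N$ denote elements of $2^{\mathbb Z}$. Let $\chi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\psi=\chi-\chi(2\,\cdot)$. The multipliers $P_{\le N}$ and $P_N$ have symbols $\chi(\xi/N)$ and $\psi(\xi/N)$. We write $P_{>N}=1-P_{\le N}$, $u_N=P_Nu$ and $u_{\le N}=P_{\le N}u$. The notation $P_{\gtrsim N}$ means $P_{>N/C}$ for a constant $C$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$.

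In Sections 2--4, $u\ne0$ is a smooth solution and $I=[0,T]$. Space-time norms are taken on $I\times\R$, with $\|\cdot\|_p=\|\cdot\|_{L^p_{t,x}}$ and $L^pL^q=L^p_tL^q_x$. Constants do not depend on $u$ or $T$. We write $f^h=f(t,x+h)$ and
\[
\bi fg=\sup_{h\in\R}\|fg^h\|_2 .
\]
For a symbol $m(\xi_1,\dots,\xi_k)$ we set
\[
m[f]=(2\pi)^{-k}\int e^{ix(\xi_1-\xi_2+\xi_3-\cdots)}m(\xi)\,\widehat f(\xi_1)\overline{\widehat f(\xi_2)}\widehat f(\xi_3)\cdots d\xi,
\]
and $m[f_1,\dots,f_k]$ is defined in the same way.

Let $\cW$ be the Banach algebra of Fourier transforms of finite measures. Its norm does not increase under composition with affine maps. It contains $C_c^\infty$, $\om\chi$, $\om'\chi$ and $(1-\chi)/\xi$. Following \cite{tao1}, we write $\cL(f_1,\dots,f_k)$ for an integral of products $f_1^{h_1}\cdots f_k^{h_k}$ against a measure of total variation $O(1)$. Some factors may be conjugated, and the $f_j$ may vary within a class with uniform bounds. A multiplier whose symbol is $O(1)$ in $\cW$ has this form. By Minkowski's inequality, estimates that are uniform under separate translations of the factors pass to such expressions.

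We use the scale invariant quantities
\begin{align*}
E_N&=N^{-\si}\|u_{\le N}\|_{L^\infty L^2}^2,\qquad \dot E_N=N^{-\si}\|u_N\|_{L^\infty L^2}^2,\qquad S_N=\|u_N\|_{L^\infty_xL^2_t}^2,\\
Q_N&=N^{1-2\al}\|u_N\|_6^6+N^{-\si-2}\sup_h\|\partial_x(u_N\bar u_{\le4N}^h)\|_2^2+N^{-\si}\sum_{M\ge8N}\bi{u_M}{u_{\le N}}^2 .
\end{align*}
Their tails are $E(N)=\sum_{M\ge N}E_M$, and likewise $\dot E(N)$, $S(N)$, $Q(N)$. All are finite. Let $E_0(N)$ and $\dot E_0(N)$ be the values of $E(N)$ and $\dot E(N)$ for $T=0$. Then
\begin{equation}\label{easy}
\begin{gathered}
E_0(N)\sim\|(N+|D|)^{s_c}\phi\|_{L^2}^2,\qquad \dot E(N)\le E(N),\\
E(K)\lesssim(N/K)^\si E(N)\quad\text{for }K\le N.
\end{gathered}
\end{equation}

Fix a base frequency $N_*$, a small number $\ep\ge E(N_*)$ and a number $\bd>Q(N_*)$. Write $\dot E=\dot E(N_*)$ and $\delta=10^{-3}\min(\si,1-\si)$. For $K\ge N_*$ define the frequency envelopes
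\[
c_K^2=\sum_{M\ge N_*}\min\Big(\frac KM,\frac MK\Big)^\delta E_M,\qquad
d_K=\sum_{M\ge N_*}\min\Big(\frac KM,\frac MK\Big)^\delta Q_M+\frac{c_K^2}\ep\,\bd .
\]
Both are positive and change by a factor at most $2^\delta$ when $K$ is doubled. Moreover
\begin{equation}\label{env}
\sum_Kc_K^2\lesssim\ep,\qquad\sum_Kd_K\lesssim\bd,\qquad c_K^2\,\bd\le\ep\, d_K .
\end{equation}

The constants are chosen in the following order. First comes a large dyadic $R=R(\al)\ge2^{20}$, then large constants $\Lambda_0$ and $C_*$, and finally a small upper bound $\ep_0$ for $\ep$. Implicit constants may depend on $R$. Until the end of Section 3 they do not depend on $C_*$. The scales at which we work are always at least $\Lambda_0N_*$, so that all comparable frequencies exceed $N_*$.

A \emph{correction} at frequency $N$ is a function $z_N\in C^1(I;L^2)$ with spectrum in $[-2N,2N]$ and the following properties. Define $U_N$, $F_N$, $G_N$ by
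\begin{equation}\label{Ueq}
U_N=u_{\le N}-z_N,\quad F_N=P_{\le N}(|u_{\le R^3N}|^2u_{\le R^3N}),\quad LU_N=F_N+G_N .
\end{equation}
We require
\begin{gather}
\|z_N\|_{L^\infty L^2}^2\le N^\si c_N^2\dot E,\label{z1}\\
N\|z_N\|_2^2+N^{-\si}\sum_{M\ge8N}\bi{u_M}{z_N}^2\le\ep^{1/2}d_N,\label{z2}
\end{gather}
and, for every $f\ge0$,
\begin{equation}\label{z3}
\begin{aligned}
\iint(N^\al|z_N|+|G_N|)f\le{}&C_*^2N^{\frac{\si-1}2}(d_N+c_N\bd)\|f\|_\infty\\
&+C_*\Big(N^\si d_N\sum_{M\ge8N}\bi{u_M}f^2\Big)^{1/2}.
\end{aligned}
\end{equation}
The subscript on these functions is a label and not a projection. By Bernstein's inequality and \eqref{env}, these properties imply
\begin{equation}\label{z4}
\sup_h\iint(N^\al|z_N|+|G_N|)(|u_{\le N}^h|+|z_N^h|)\lesssim C_*N^\si d_N .
\end{equation}

A function is \emph{of order $K$} if it is a sum of $O(1)$ terms $\cL(u_{\le K'})$ and $\cL(z_{K'})$ with $K'\sim K$, where the $z_{K'}$ are corrections. Such functions are denoted by $w,w_1,w_2$. We write $\dot w_K$ for a function of order $K$ with spectrum in $|\xi|\gtrsim K$. It is a sum of terms $\cL(u_{K'})$ and $\cL(z_{K'})$ with $K'\sim K$.

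\begin{lem}\label{basic}
If $w,w_1,w_2$ are of order $K$, then
\begin{gather}
K^{\frac12}\|w\|_{L^\infty L^2}+\|w\|_\infty\lesssim K^{\frac\al2}c_K,\qquad\sum_MM^{-\si}\|\dot w_M\|_{L^\infty L^2}^2\lesssim\dot E,\label{b0}\\
\sum_{M\gg K}\bi{\dot w_M}w^2\lesssim K^\si d_K,\label{b1}\\
\|P_{\gtrsim K}(w_1\bar w_2)\|_2^2+K^{-2}\|\partial_x(\dot w_K\bar w)\|_2^2\lesssim K^\si d_K,\label{b2}\\
\|\dot w_Mw_1w_2\|_2^2\lesssim K^{2\al-1}d_K\qquad(M\gtrsim K).\label{b3}
\end{gather}
If $w=\cL(u_{\le K})$, the sum in \eqref{b1} may run over all $M$ for which $\dot w_M$ has spectrum in $|\xi|\ge16K$.
\end{lem}

\begin{proof}
Bernstein's inequality and \eqref{z1} give \eqref{b0}. For \eqref{b1} we use the last term of $Q$, the bound \eqref{z2}, and $\bi{z_M}w^2\lesssim M^{-1}d_MK^\al$. When $M\gg K$, \eqref{b3} follows from \eqref{b0} and \eqref{b1}.

In the remaining cases all factors are of order $K$. If one of them is a correction, we place it in $L^2$ and the others in $L^\infty$. Otherwise, the expressions in \eqref{b2} reduce to $K^{-1}\partial_x\cL(u_{K'},\bar u_{\le4K'})$ with $K'\sim K$ and to their conjugates. These are bounded by the second term of $Q_{K'}$. In \eqref{b3} the first factor is $u_{K'}$. We split each of the others into $u_{\le K'/8}$ and $O(1)$ dyadic pieces, and use the third and first terms of $Q$.
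\end{proof}

The next lemma is a version of the density-flux identities of \cite{it1}. Up to scaling, it will be applied to finitely many symbols.

\begin{lem}\label{law}
Let $z_N$ be a correction and $U=U_N$. Let $b=b_0(\cdot/N)$, where $b_0\in C_c^\infty((-1,1)^2)$ is real, symmetric and constant near the origin. There are real functions
\[
\rho=b[U]+e,\qquad j=(vb)[U]+N^\si e'
\]
such that
\[
\partial_t\rho+\partial_xj=\Sigma,\qquad\|\Sigma\|_1\lesssim C_*N^\si d_N .
\]
Here $e$ and $e'$ have the form $N^{-\al}\cL(\dot w_N,w,w,w)$, with factors of order $N$. If $|\xi_1|,|\xi_2|\ge\mu\sim N$ on $\supp b$, two of the four factors have spectrum in $|\xi|\ge\mu/4$.

For $N=1$ we have, more precisely, $e=-\re q_0[U]$ and $e'=\re q_1[U]+e''$. The term $e''$ has the above form and has spectrum in $|\xi|\gtrsim1$. The real symbols $q_0,q_1\in C_c^\infty$ can be supported in any given neighborhood of
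$\Delta=\{(\xi,\xi,\xi,\xi):(\xi,\xi)\in\supp\nabla b\}$, and
\begin{equation}\label{diag}
\om'(\xi)q_0(\xi,\xi,\xi,\xi)+q_1(\xi,\xi,\xi,\xi)=\tfrac12\beta'(\xi),\qquad\beta(\xi)=b(\xi,\xi).
\end{equation}
\end{lem}

\begin{proof}
By scaling let $N=1$, and put $\ell=u_{\le R^3}$. From \eqref{Ueq},
\[
\partial_tb[U]+\partial_x(vb)[U]=2\im\big(b[|\ell|^2\ell,\ell]+b[G_1,U]-b[F_1,z_1]\big).
\]
The last two terms are $O(C_*d_1)$ in $L^1$. Indeed, \eqref{z4} applies to $G_1$ and to the part $|u_{\le1}|^2u_{\le1}$ of $|\ell|^2\ell$. The rest of $|\ell|^2\ell$ is in $L^2$ by \eqref{b3}, and we use \eqref{z2}.

The first term is $-iq[\ell]$, where $\zeta=\xi_1-\xi_2+\xi_3-\xi_4$ and
\[
2q=b(\xi_2+\zeta,\xi_2)+b(\xi_4+\zeta,\xi_4)-b(\xi_1,\xi_1-\zeta)-b(\xi_3,\xi_3-\zeta).
\]
The support of $q$ meets the diagonal only in $\Delta$, and $0\notin\Delta$. Let $\theta$ be a smooth cutoff to a small neighborhood of $\Delta$, equal to $1$ near $\Delta$.

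The frequencies of $\ell$ are bounded, so $(1-\theta)q$ is supported at distance $\gtrsim1$ from the diagonal. Its part with $|\zeta|\gtrsim1$ is the $x$-derivative of a quartic form, and gives $e''$. Where $|\zeta|\ll1$, either $|\xi_1-\xi_2|,|\xi_3-\xi_4|\gtrsim1$ or $|\xi_1-\xi_4|,|\xi_3-\xi_2|\gtrsim1$. After a partition of unity, this part is $O(d_1)$ in $L^1$ by \eqref{b2}.

In $(\theta q)[\ell]$ we replace $\ell$ by $U$. By \eqref{z2} and \eqref{b3} the error is $O(d_1)$ in $L^1$. On $\zeta=0$ we have, for any smooth $f$,
\[
f(\xi_1)-f(\xi_2)+f(\xi_3)-f(\xi_4)=y_1y_2\int_0^1\!\!\int_0^1f''(\xi_1-\tau_1y_1-\tau_2y_2)\,d\tau_1d\tau_2,
\]
where $y_1=\xi_1-\xi_2$ and $y_2=\xi_1-\xi_4$. Let $\Omega=\om(\xi_1)-\om(\xi_2)+\om(\xi_3)-\om(\xi_4)$. Taking $f=\beta$ and $f=\om$, we see that $q/\Omega$ is smooth on $\{\zeta=0\}$ near $\Delta$. Extending it smoothly and dividing the remainder by $\zeta$, we get
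\[
\theta q=\Omega q_0+\zeta q_1 .
\]
Differentiation in $\xi_3$ on the diagonal gives \eqref{diag}.

Now $-i(\theta q)[U]$ equals $\partial_tq_0[U]-\partial_xq_1[U]$, up to terms in which one argument of $q_0$ is $F_1+G_1$. These are $O(C_*d_1)$ in $L^1$ by \eqref{z4} and \eqref{b3}, since all four frequencies are $\sim1$ and $\|P_{\gtrsim1}F_1\|_2^2\lesssim d_1$. Taking real parts gives the identity. Finally, if $|\xi_1|,|\xi_2|\ge\mu$ on $\supp b$, then at each point of $\supp q$ two of the $|\xi_k|$ are at least $\mu/3$.
\end{proof}

\section{High to Low Interactions}

\begin{prop}\label{corr}
If $\ep\le\ep_0$, there are corrections at all frequencies $N\ge\Lambda_0N_*$, and they vanish for large $N$.
\end{prop}

The proof is a downward induction. To state the inductive step we rescale so that $N=1$, and write $P=P_{\le1}$, $c=c_1$, $d=d_1$. We also introduce a dyadic parameter $B\ge R^2$, which will be needed again in Section 5. Implicit constants do not depend on it. Let
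\[
\tau_B=\sum_{M\ge B}c_M^2,\qquad\gamma_B=B^{-\delta}d+c\sum_{M\ge B}d_M .
\]
We call a function $G$ \emph{negligible} if, for all $f\ge0$,
\begin{equation}\label{neg}
\iint|G|f\lesssim C_*\gamma_B\|f\|_\infty+\Big(d\sum_{M\ge B/R}\bi{u_M}f^2\Big)^{1/2}.
\end{equation}

\begin{lem}\label{key}
Suppose that there are corrections at all frequencies $M>1$, vanishing for large $M$. Then
\[
P(|u|^2u)=F+i\partial_tz+G,
\]
where $\|F\|_{L^\infty L^2}\le C(B)$, both $z$ and $G$ are negligible, $z\in C^1(I;L^2)$ has spectrum in $[-2,2]$, and
\begin{equation}\label{zest}
\|z\|_{L^\infty L^2}^2\lesssim\tau_Bc^2\dot E,\qquad\|z\|_2^2+\sum_{M\ge8}\bi{u_M}z^2\lesssim\tau_Bd .
\end{equation}
If $B=R^2$, one can take $F=F_1$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{corr}]
For large $N$ take $z_N=0$. Then $\|G_N\|_1$ decays faster than any power of $N$, while $c_N\gtrsim_uN^{-\delta}$. So \eqref{z3} holds.

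For the inductive step apply Lemma \ref{key} with $B=R^2$. Put $z_1=z$, so that $G_1=G+\om(D)z$. Since $\tau_B\lesssim\ep$, \eqref{zest} gives \eqref{z1} and \eqref{z2} for small $\ep_0$. Since $\gamma_B\lesssim d+c\bd$, \eqref{neg} gives \eqref{z3} once $C_*$ exceeds the implicit constants.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
In this proof all dyadic numbers are at least $1$, and $P_1$ means $P_{\le1}$. The sign $\lessapprox$ allows the loss of a factor $M^{10\delta}$, where $M$ is the largest frequency in the formula. This absorbs logarithms and the variation of the envelopes.

Negligibility is preserved by $\cL$ and by pointwise domination. It holds if $\|G\|_1\lesssim C_*\gamma_B$. By Cauchy--Schwarz and \eqref{z2}, it also holds if
\begin{equation}\label{crit}
|G|\le\sum_{M\gtrsim B}\cL(|\dot w_M|,k_M),\qquad\sum_M\|k_M\|_2^2\lesssim d,
\end{equation}
provided that the pieces $u_K$ occurring in the $\dot w_M$ have $K\ge B/R$. This proviso holds in each application below.

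\subsection*{Step 1: The gauge}
For $M\ge B$ apply Lemma \ref{law} at frequency $4M$ to the symbol
\[
\frac{M^\si}{v(\xi_1,\xi_2)}\,\psi\Big(\frac{\xi_1+\xi_2}{2M}\Big)\chi\Big(\frac{8(\xi_1-\xi_2)}M\Big),
\]
and apply $M^{-\si}P_{\le M/8R}$ to the resulting identity. We obtain real functions with spectra in $|\xi|\le M/4R$ such that
\begin{equation}\label{d1}
\partial_t\rho_M+\partial_xj_M=\Sigma_M,\quad\|\Sigma_M\|_1\lesssim C_*d_M,\quad M^\si|\rho_M|+|j_M|\le\cL(|\dot w_M|^2).
\end{equation}
Here and in \eqref{d2}, $\dot w_M$ has spectrum in $|\xi|\ge M/32$. Let
\[
p_M=\psi\Big(\frac{\xi_1+\xi_2}{2M}\Big)\chi\Big(\frac{8R(\xi_1-\xi_2)}M\Big).
\]
By \eqref{z2} and \eqref{b3}, both $j_M-p_M[u]$ and $M^\si(\rho_M-(p_M/v)[u])$ have the form
\begin{equation}\label{d2}
\cL(\dot w_M,y_M),\qquad\|y_M\|_2^2\lesssim M^{-1}d_M .
\end{equation}
Lemma \ref{basic} also gives
\begin{equation}\label{d3}
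\|\partial_x\rho_M\|_2^2+\|\rho_M\|_4^4\lesssim M^{2-\si}d_M,\qquad
\nu:=\sum_{M\ge B}\|\rho_M\|_{L^\infty L^1}\lesssim\min(\tau_B,\dot E).
\end{equation}

The kernel of $\partial_x^{-1}P_{>1}$ is in $L^1\cap L^\infty$. We set
\[
\Theta=-2\sum_{M\ge B}\partial_x^{-1}P_{>1}\rho_M,\qquad g=e^{i\Theta},\qquad\Sigma=\sum_{M\ge B}\Sigma_M .
\]
These series, and those below, converge rapidly because $u$ is smooth and $z_M=0$ for large $M$. We have
\begin{equation}\label{thetat}
\Theta_t=2\sum_{M\ge B}P_{>1}j_M-2\partial_x^{-1}P_{>1}\Sigma .
\end{equation}
Let $\Gamma$ be the multiplier with symbol $\om(\xi)/\xi$. From the equation and $\om(D)=D\Gamma$ we get
\begin{equation}\label{id}
|u|^2u=-i\partial_t((g-1)u)+D((g-1)\Gamma u)+g\big(|u|^2u-\Theta_tu-\Theta_x\Gamma u\big).
\end{equation}
The last bracket equals $\mathcal C(u)+T_1+T_2+T_3+T_4$, where
\begin{gather*}
\mathcal C(u)=|u|^2u-2\sum_{M\ge B}\big(p_M[u]\,u_{\le M/R}-P_{>1}((p_M/v)[u])\,\Gamma u_{\le M/R}\big),\\
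T_1=2u\,\partial_x^{-1}P_{>1}\Sigma,\qquad T_2=2u\sum_{M\ge B}Pj_M,\\
T_3=-2\sum_{M\ge B}\sum_{K>M/R}\big(j_Mu_K-(P_{>1}\rho_M)\Gamma u_K\big),
\end{gather*}
and $T_4=\sum_{M\ge B}\cL(\dot w_M,y_M,u_{\le M/R})$ collects the errors \eqref{d2}.

\subsection*{Step 2: The frequency components of $g$}
Let $\widetilde P_K=P_{\le8K}-P_{\le K/16}$. If $K\ge16$ and $f$ has spectrum in $K/4\le|\xi|\le4K$, then
\begin{equation}\label{pair}
P(gf)=P((g-1)f)=P(f\,\widetilde P_Kg).
\end{equation}
Put $V_K=|\widetilde P_Kg|$ for $K\ge16$, and $V_K=|g-1|$ for $K\le8$. Since $\Theta$ and $\Theta_x$ are $O(\nu)$ in $L^\infty L^1$,
\begin{equation}\label{v1}
\|V_K\|_\infty+K\|V_K\|_{L^\infty L^1}\lesssim\nu .
\end{equation}

Let $C\ge R$ be any constant, with $C=R$ if $K\le8$. We claim that $V_K=V_K'+V_K''$, where both parts are nonnegative, $V_K''=0$ if $CK\le B$, and
\begin{equation}\label{v2}
V_K'\le K^{-1}\sum_{M\ge\max(B,CK)}M^{-\si}\cL(|\dot w_M|^2),\qquad\|V_K''\|_2^2\lesssim K^{-2-\si}d_K .
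\end{equation}
For $K\le8$ this follows from $|g-1|\le|\Theta|$. Otherwise write $\Theta=\Theta'+\Theta''$, where $\Theta''$ contains the terms with $M<CK$. Then
\[
\widetilde P_Kg=\partial_x^{-1}\widetilde P_K(ig\Theta_x')+\partial_x^{-2}\widetilde P_K\big(-g\Theta_x''\Theta_x'+ig\Theta_{xx}''-g(\Theta_x'')^2\big).
\]
As $\|\Theta''_x\|_\infty\lesssim K$, the first two terms obey the bound for $V_K'$. The last two obey the bound for $V_K''$, by \eqref{d3}. This proves the claim.

We draw two consequences, both for $K\ge16$. If $w$ is of order $M\lesssim K$, then
\begin{equation}\label{v3}
\iint V_K|\dot w_K||w|^2\lessapprox K^{\frac{\si-1}2}(M/K)^\si d .
\end{equation}
To see this take $C$ large. By \eqref{b0} and \eqref{b1}, $V_K'$ contributes $\lesssim K^{\al/2}K^{-1-\si}M^\si d_M$. By \eqref{b3}, $V_K''$ contributes $\lessapprox K^{-1-\si/2}M^{\si+1/2}d$.

Next, if $M\gtrsim K$, then
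\begin{equation}\label{v4}
\bi{u_M}{V_K}^2\lessapprox K^{-1}(M/K)^\al d .
\end{equation}
For $V_K''$ this follows from $\|u_M\|_\infty\lesssim M^{\al/2}$. In the majorant of $V_K'$, the terms of frequency $\sim M$ contribute $\lesssim K^{-2}Md_M$ by \eqref{b3}. For the other terms we bound one factor $V_K'$ by $1$ and apply \eqref{b1}. They contribute $\lessapprox K^{-1}d$.

\subsection*{Step 3: The first two terms in \eqref{id}}
Let $w$ be of order $K$, let $V\ge0$, and put $Z(V,w)=(1+x^2)^{-1}*(V|w|)$. Then $Z=Z(V,w)$ satisfies
\begin{equation}\label{maj}
\begin{gathered}
\|Z\|_{L^\infty L^2}+\|Z\|_\infty\lesssim\|V\|_{L^\infty L^2}\|w\|_{L^\infty L^2},\\
\|Z\|_2^2+\sum_{M\ge8}\bi{u_M}Z^2\lesssim K^\si\big(\|Vw\|_2^2+\|V\|_{L^\infty L^2}^2d_K\big).
\end{gathered}
\end{equation}
The first line is Young's inequality. In the second, for $M\lesssim K$ we use $Z^2\lesssim(1+x^2)^{-1}*|Vw|^2$ and $\|u_M\|_{L^\infty L^2}^2\lesssim M^\si$. For $M\gg K$ we use $Z^2\le\|V\|_{L^\infty L^2}^2\cL(|w|^2)$ and \eqref{b1}.

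From \eqref{v1}, and \eqref{v2} with $C=R$, we obtain
\[
\|V_K\|_{L^\infty L^2}\lesssim\nu K^{-1/2},\qquad\|V_Ku_K\|_2^2\lesssim\tau_BK^{-1}d_K .
\]
Here we used $c_K^2\lesssim\tau_B$ when $V_K''\ne0$. Since $\si<1$, the bounds \eqref{maj} can be summed in $K$. Hence $Z_*=\sum_KZ(V_K,u_K)$ is bounded and satisfies \eqref{zest}. By \eqref{pair}, $|P((g-1)u)|\lesssim Z_*$.

Both $P((g-1)u)$ and $PD((g-1)\Gamma u)$ are dominated by $\sum_KK^\si\cL(V_K,|u_K|)$, and this sum satisfies \eqref{crit}. Indeed, for $V_K'$ we single out one factor $\dot w_M$ and get
\[
\|k_M\|_2\lesssim\sum_{K\le M/R}K^{\si-1}M^{-\si}\bi{\dot w_M}{u_K}\lesssim M^{-\si/2}d^{1/2}.
\]
For $V_K''$ we single out $u_K$ and get $\|k_K\|_2\lesssim K^{\si/2-1}d_K^{1/2}$. So both functions are negligible.

\subsection*{Step 4: The terms $P(gT_k)$ are negligible}
By Bernstein's inequality and \eqref{v1},
\[
\|P_{\le4K}(gu)\|_\infty\lesssim\|u_{\le64K}\|_\infty+K\sum_{M>64K}\|V_Mu_M\|_{L^\infty L^1}\lesssim K^{\al/2}c_K .
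\]
Decomposing $\Sigma$ dyadically and using $\al<2$, we find
\[
\|P(gT_1)\|_1\lesssim\sum_KK^{\frac\al2-1}c_K\|\Sigma\|_1\lesssim C_*\gamma_B .
\]

In $P(gT_2)$ we can replace $gu$ by $P_{\le4}(gu)$, which is dominated by $\cL(|u_{\le64}|)+CZ_*$. So \eqref{crit} holds by \eqref{d1}, \eqref{b1} and Step 3.

Each term of $T_3$ has spectrum in $K/4\le|\xi|\le4K$. By \eqref{pair}, \eqref{d1} and \eqref{v3}, the terms with a given $K$ contribute $\lessapprox K^{(\si-1)/2}d$ to $\|P(gT_3)\|_1$. The sum over $K>B/R$ is $O(B^{-\delta}d)$.

Finally, $\|T_4\|_1\lesssim\sum_{M\ge B}M^{(\si-1)/2}d_M\lesssim B^{-\delta}d$ by \eqref{b1} and \eqref{d2}.

\subsection*{Step 5: The cubic term}
Let $\ell=u_{\le RB}$ and $F=P(g\,\mathcal C(\ell))$. Clearly $\|F\|_{L^\infty L^2}\le C(B)$. If $B=R^2$, then
\[
F-F_1=P\big((g-1)|\ell|^2\ell\big)+P\big(g(\mathcal C(\ell)-|\ell|^2\ell)\big)
\]
satisfies \eqref{crit}. For the first term take $k_M=M^{-\si}|\dot w_M||\ell|^3$ and use \eqref{b3}. The second consists of $O(1)$ terms, for which $k_M=|\dot w_Mu_{\le M/R}|$.

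It remains to treat $P(g(\mathcal C(u)-\mathcal C(\ell)))$. We symmetrize the symbol of $\mathcal C(u)-\mathcal C(\ell)$ in $\xi_1,\xi_3$, and put $\xi_4=\xi_1-\xi_2+\xi_3$. We then multiply it by the symbols of $P_{K_k}$ in $\xi_k$, $1\le k\le4$, and call the result $m$. Thus $\|m\|_{\cW}\lesssim1$. By symmetry we may assume $K_1\ge K_3$. Let
\[
M=\max_kK_k\ge RB,\qquad K=K_3 .
\]
There are $O(\log^4M)$ pieces with a given $M$. We distinguish four cases.

\subsection*{Case $K_4\ge M/R^2$}
One of the inputs has frequency $\sim M$. By \eqref{pair} and \eqref{v3}, $\|P(g\,m[u])\|_1\lessapprox M^{(\si-1)/2}d$.

\medskip
In the other three cases $K_4<M/R^2$. Then $K_1\ge M/16$, and we claim that
\begin{equation}\label{gain}
\|m\|_{\cW}\lesssim(K/M)^\si .
\end{equation}
This needs proof only if $K<M/R^2$, in which case $|\xi_1-\xi_2|\le4M/R^2$. On the region in question $p_{M'}(\xi_3,\xi_2)=0$ for all $M'$, and
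\[
\sum_{M'\ge B}p_{M'}(\xi_1,\xi_2)\chi(R\xi_3/M')=1 .
\]
So the first two terms of $\mathcal C$ cancel. Apart from cutoffs, what is left is
\[
(1-\chi(\xi_1-\xi_2))\,\frac{\om(\xi_3)}{\xi_3\,v(\xi_1,\xi_2)},
\]
and \eqref{gain} follows.

\subsection*{Case $K\le M^{3/5}$}
Here $K\le M/R$ and $K_2\ge M/128$. We apply \eqref{crit}, singling out $u_{K_1}$. The $L^2$ norm of the other factor is at most a constant times
\[
(K/M)^\si\bi{u_{K_2}}{u_K}\lessapprox K^{3\si/2}M^{-\si}d^{1/2}\le M^{-\si/10}d^{1/2}.
\]

\subsection*{Case $K>M^{3/5}$ and $K_4\ge K/R$}
Again $K\le M/R$, and also $K_4\ge16$. By \eqref{pair}, \eqref{v4} and \eqref{b1},
\[
\|P(g\,m[u])\|_1\lesssim\Big(\frac KM\Big)^\si\bi{u_{K_1}}{V_{K_4}}\bi{u_{K_2}}{u_K}
\lessapprox\Big(\frac M{K^2}\Big)^{\frac{1-\si}2}d\le M^{-\frac{1-\si}{10}}d .
\]

\subsection*{Case $K>M^{3/5}$ and $K_4<K/R$}
Let $\Omega=\om(\xi_1)-\om(\xi_2)+\om(\xi_3)$. We have
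\[
\Omega=-\xi_1\xi_3\int_0^1\!\!\int_0^1\om''(\tau_1\xi_1+\tau_2\xi_3)\,d\tau_1d\tau_2+O(K_4M^\si).
\]
Hence $|\Omega|\gtrsim KM^\si$ if $R$ is large.

If $K\ll M$, write $\Omega=(\xi_4-\xi_3)v(\xi_1,\xi_2)+\om(\xi_3)$. This shows that $\Omega/(KM^\si)$ has bounded derivatives in the variables $(\xi_1/M,\xi_3/K,\xi_4/K)$. If $K\sim M$ and $K_2>1$, the same holds in the variables $(\xi_1/M,\xi_2/K_2,\xi_4/M)$. If $K_2=1$, we expand $1/\Omega$ in powers of $\om(\xi_2)/(\om(\xi_1)+\om(\xi_3))$, which is $O(M^{-\al})$ in $\cW$ after localization. In all cases \eqref{gain} gives
\begin{equation}\label{lam}
\|m/\Omega\|_{\cW}\lesssim\lambda M^{-\al},\qquad\lambda=(M/K)^{1-\si},\qquad\lambda M^{\frac{\si-1}2}\le M^{-\frac{1-\si}{10}}.
\end{equation}

Let $U=U_{2M}$ and $Y=(m/\Omega)[U]$. Since $|\xi_2-\xi_3|=|\xi_1-\xi_4|\gtrsim M$,
\begin{equation}\label{Y}
Y=\lambda M^{-\al}\cL\big(P_{K_1}U,\,P_{\gtrsim M}(w_1\bar w_2)\big)
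\end{equation}
with $w_1,w_2$ of order $M$. Define $\mathcal E$ by $m[u]=i\partial_tY+\mathcal E$. Then
\[
P(g\,m[u])=i\partial_tP(gY)+P(g\,\mathcal E)+P(g\,\Theta_tY).
\]

We first show that
\begin{equation}\label{Eest}
\|\mathcal E\|_1\lesssim C_*\lambda M^{\frac{\si-1}2}d_M .
\end{equation}
The function $\mathcal E$ consists of $m[u]-m[U]$ and of the terms in which one argument of $m/\Omega$ is $F_{2M}+G_{2M}$. The terms containing $z_{2M}$ or $G_{2M}$ in this way satisfy \eqref{Eest} by \eqref{z4} and \eqref{b0}. If $F_{2M}$ is the first argument, we use \eqref{b3} for $P_{K_1}F_{2M}$ and \eqref{b2} for the other pair. If it is the second or third argument, then $P_{K_1}U$ multiplies a product $(w_1\bar w_2)(w_3\bar w_4)$ projected to frequencies $\gtrsim M$. One of the two pairs can then be projected to frequencies $\gtrsim M$. We apply \eqref{b2} to that pair and \eqref{b3} to the other three factors. This proves \eqref{Eest}.

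Next we use \eqref{thetat} to estimate $\Theta_tY$ in $L^1$. The source contributes
\[
\lesssim\|\Sigma\|_1\|Y\|_{L^\infty L^1}\lessapprox C_*\gamma_B\lambda M^{\frac{\si-1}2}.
\]
By \eqref{d1}, the fluxes contribute $\lesssim\sum_{M'}\iint\cL(|\dot w_{M'}|^2)|Y|$. For $M'\gg M$ we place one factor of $Y$ in $L^\infty$ and use \eqref{b1}. For $M'\lesssim M$ we apply \eqref{b3} to $|\dot w_{M'}|^2P_{K_1}U$, and \eqref{b2} to the other factor in \eqref{Y}. The total is $\lessapprox\lambda M^{(\si-1)/2}d$. By \eqref{lam}, the sum of $P(g\,\mathcal E)+P(g\,\Theta_tY)$ over all pieces is negligible.

Finally, $|P(gY)|$ is dominated by an average of functions $Z(V,\dot w_M)$, where $V=\lambda M^{-\al}|P_{\gtrsim M}(w_1\bar w_2)|$. Lemma \ref{basic} gives
\[
\|V\|_{L^\infty L^2}\lesssim\lambda M^{-\frac12}c_M^2,\quad\|V\|_2\lesssim\lambda M^{-\frac{1+\al}2}d_M^{1/2},\quad\|V\dot w_M\|_2\lesssim\lambda M^{-\frac12}c_Md_M^{1/2}.
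\]
Also $\|\dot w_M\|_{L^\infty L^2}^2\lesssim M^\si\dot E$ and $c_M^2\le\tau_B$. By \eqref{maj} and \eqref{lam}, the sum $\sum P(gY)$ over all pieces satisfies \eqref{zest}. It is negligible by \eqref{crit} with $k_M=V$.

The bounds in the first three cases decay like a power of $M$, so those pieces have a negligible sum. The lemma follows with $z=-P((g-1)u)+\sum P(gY)$.
\end{proof}

\section{Bilinear Estimates}

From now on $C_*$ is absorbed in the implicit constants.

\begin{prop}\label{rec}
There are a dyadic number $\Lambda$ and $\ep_0>0$ such that $E(N)\le\ep_0$ implies
\begin{align}
E(N)&\lesssim E_0(N)+Q(N),\label{r1}\\
\dot E(\Lambda N)&\lesssim\dot E_0(N)+E(N)\dot E(N)+Q(N),\label{r2}\\
S(\Lambda N)&\lesssim\dot E(N)+Q(N)+E(N)S(N),\label{r3}\\
Q(\Lambda N)&\lesssim E(N)\dot E(N)+E(N)^{1/2}Q(N).\label{r4}
\end{align}
\end{prop}

\begin{proof}
We rename the given frequency $N_*$ and take $\ep=E(N_*)$ and $\Lambda\gg\Lambda_0$. At the end we let $\bd$ decrease to $Q(N_*)$. Proposition \ref{corr} supplies the corrections.

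For the first three estimates we use Lemma \ref{law} at frequency $4M$, where $M\ge\Lambda N_*$. Take $b=\chi(\xi_1/M)\chi(\xi_2/M)$ and integrate the conservation law over $[0,t]\times\R$. With \eqref{z1} this gives
\[
E_M\lesssim M^{-\si}\|\phi_{\le M}\|_{L^2}^2+\ep c_M^2+d_M .
\]
We sum in $M$, use \eqref{easy} and absorb $\ep^2$. This proves \eqref{r1}.

Taking $b=\psi(\xi_1/M)\psi(\xi_2/M)$ gives \eqref{r2} in the same way, because now $|e|\le\ep\cL(|\dot w_M|^2)$.

For \eqref{r3} let $a=1_{\pm\xi>0}\psi(\xi/M)$ and $b=M^\si a(\xi_1)a(\xi_2)/v$. Integrating over $I\times(-\infty,x]$ we get
\[
\|a(D)U_{4M}\|_{L^\infty_xL^2_t}^2\lesssim M^{-\si}\|\dot w_M\|_{L^\infty L^2}^2+d_M+\ep\|\dot w_M\|_{L^\infty_xL^2_t}^2 .
\]
Since $\|z_M\|_{L^\infty_xL^2_t}^2\lesssim M\|z_M\|_2^2\le d_M$, summation gives \eqref{r3}.

We turn to \eqref{r4}. Let $(\rho,j,\Sigma)$ and $(\tilde\rho,\tilde j,\tilde\Sigma)$ be two laws from Lemma \ref{law}. Differentiating $\iint_{x>y}\rho(x)\tilde\rho^h(y)\,dxdy$ in time, we obtain
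\begin{equation}\label{mor}
\Big|\iint(j\tilde\rho^h-\rho\tilde j^h)\Big|\le2\|\rho\|\|\tilde\rho\|+\|\rho\|\|\tilde\Sigma\|_1+\|\Sigma\|_1\|\tilde\rho\|,
\end{equation}
where $\|\cdot\|$ is the norm of $L^\infty L^1$.

We begin with two laws at the same frequency $N$, and rescale so that $N=1$ and $U=U_1$. At least one of the two symbols will be supported away from the axes. Then the right side of \eqref{mor} is $O(\mathcal R_1)$, where
\[
\mathcal R_N=\ep N^{-\si}\|\dot w_N\|_{L^\infty L^2}^2+\ep^{1/2}d_N,\qquad\sum_N\mathcal R_N\lesssim\ep\dot E+\ep^{1/2}\bd .
\]
The left side contains terms of degree four, six and eight. By \eqref{b0} and \eqref{b3}, the quartic parts of the densities and fluxes are $O(c_1d_1^{1/2})$ in $L^2$. So the terms of degree eight are $O(\mathcal R_1)$. The terms of degree six that contain $e''$ are $O(\mathcal R_1)$ by \eqref{b2}.

The remaining terms of degree six have $|\xi_1|,\dots,|\xi_4|\sim1$. Such a term is $O(\mathcal R_1)$ if its symbol is the product of an element of $\cW$ and a $C_c^\infty$ function that vanishes on the diagonal. Indeed, the latter function is a combination, with smooth coefficients, of
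\[
\xi_1-\xi_2,\quad\xi_1-\xi_4,\quad\xi_1-\xi_6,\quad\xi_2-\xi_3,\quad\xi_2-\xi_5 .
\]
The term is therefore bounded by $\|\partial_x(\dot w_1\bar w)\|_2\|\dot w_1ww\|_2\|w\|_\infty\lesssim c_1d_1$.

Fix $\xi_0$ and $\tilde\xi_0$ with $\frac1{32}\le|\xi_0|\le\frac18$ and $|\tilde\xi_0|\le\frac12$. Let $\kappa>0$ be small, depending on this pair.

\subsection*{Case $\xi_0=\tilde\xi_0$}
Let $\vartheta=\chi((\xi-\xi_0)/\kappa)$, $a=\vartheta^3$, $W=a(D)U$ and $X=\vartheta^2(D)U$. Consider the symbols $a(\xi_1)a(\xi_2)$ and $\frac12(\xi_1+\xi_2)a(\xi_1)a(\xi_2)$, and denote their laws by the indices $0$ and $1$. By \eqref{mor},
\[
\iint\big(j_1\rho_0^h-\rho_1j_0^h-j_0\rho_1^h+\rho_0j_1^h\big)=O(\mathcal R_1).
\]

The quartic part acts on $(W,\bar W,W^h,\bar W^h)$, with $\xi_1-\xi_4=\xi_2-\xi_3$. By \eqref{vel} its symbol is
\[
(\xi_1-\xi_4)\big(v(\xi_1,\xi_2)-v(\xi_4,\xi_3)\big)=(\xi_1-\xi_4)(\xi_2-\xi_3)\,k .
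\]
Here $k$ is an average of $\om''$ over convex combinations of the four frequencies. On the relevant region $k=\om''(\xi_0)+O(\kappa)$ in $\cW$.

The sextic part, without $e''$, is the real part of the sum of two forms. One has four factors $U$ and two factors $U^h$, and in the other the roles are exchanged. By \eqref{diag}, the symbol of each equals
\[
\tfrac12\big(a^2(\xi a^2)'-\xi a^2(a^2)'\big)=\tfrac12a^4=\tfrac12\vartheta^{12}
\]
on the diagonal. This is where the defocusing sign is used. Subtracting $\frac12\prod_{k=1}^6\vartheta^2(\xi_k)$ from these symbols, we arrive at
\begin{multline*}
\om''(\xi_0)\|\partial_x(W\bar W^h)\|_2^2+\frac12\iint\big(|X|^4|X^h|^2+|X|^2|X^h|^4\big)\\
\le C\kappa\sup_{h'}\|\partial_x(W\bar W^{h'})\|_2^2+C_\kappa\mathcal R_1 .
\end{multline*}
For small $\kappa$ it follows that
\begin{equation}\label{m1}
\sup_h\|\partial_x(W\bar W^h)\|_2^2+\|X\|_6^6\lesssim\mathcal R_1 .
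\end{equation}

\subsection*{Case $\xi_0\ne\tilde\xi_0$}
Let $a=\chi((\xi-\xi_0)/\kappa)$, $\tilde a=\chi((\xi-\tilde\xi_0)/\kappa)$, $W=a(D)U$ and $\tilde W=\tilde a(D)U$. For small $\kappa$ the two cutoffs have disjoint supports and are constant near $0$. We apply \eqref{mor} to the symbols $a(\xi_1)a(\xi_2)$ and $\tilde a(\xi_1)\tilde a(\xi_2)$. We choose the neighborhoods in Lemma \ref{law} so small that the sextic symbols vanish near the diagonal.

The quartic part acts on $(W,\bar W,\tilde W^h,\overline{\tilde W^h})$ with symbol $v(\xi_1,\xi_2)-v(\xi_3,\xi_4)$. By \eqref{vel} this is the nonzero constant $\om'(\xi_0)-\om'(\tilde\xi_0)$, up to an error which tends to zero in $\cW$ with $\kappa$. Taking the supremum in $h$ and absorbing the error, we get
\begin{equation}\label{m2}
\bi W{\tilde W}^2\lesssim\mathcal R_1 .
\end{equation}

By compactness, finitely many of the open boxes on which these cutoffs equal $1$ cover all pairs $(\xi_0,\tilde\xi_0)$. We add \eqref{m1} and \eqref{m2} with a partition of unity, and return from $U$ to $u$ by \eqref{z2}. This shows that the first two terms of $Q_{N/16}$ are $O(\mathcal R_N)$.

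In the last term of $Q_K$, the summands with $8K\le M\lesssim K$ are bounded by the second term of $Q_M$. So only one case is left.

\subsection*{Case $M\gg K$}
Cover $M/2\le|\xi|\le2M$ by $O(1)$ cutoffs $a$ of width $\kappa M$, and let $\tilde a=\chi(\xi/K)$. Put $W=a(D)U_{4M}$ and $\tilde W=\tilde a(D)U_{4K}$. We apply \eqref{mor} to the corresponding laws.

If $\kappa$ and $K/M$ are small, the quartic symbol is a constant of size $\sim M^\si$, up to an error of at most half that size in $\cW$. By \eqref{b0}, the terms of higher degree are bounded by $C\ep M^\si\bi{\dot w_M}w^2$ with $w$ of order $K$. Hence
\[
K^{-\si}\bi W{\tilde W}^2\lesssim c_K^2M^{-\si}\|\dot w_M\|_{L^\infty L^2}^2+c_M^2d_K+c_K^2d_M+\ep K^{-\si}\bi{\dot w_M}w^2 .
\]
By \eqref{env}, \eqref{b0} and \eqref{b1}, the sum over $M\gg K\ge\Lambda N_*$ is $O(\ep\dot E+\ep\bd)$. By \eqref{z2}, replacing $U_{4M}$ and $U_{4K}$ by $u$ costs $O(\ep^{1/2}\bd)$. This proves \eqref{r4}.
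\end{proof}

\section{Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}}

By the symmetry $u\mapsto\bar u(-t)$ it suffices to consider positive times. Bernstein's inequality gives, when $E(N)\le1$,
\[
Q(N)\lesssim Q(\Lambda N)+TN^\al E(N)^2,\qquad S(N)\lesssim S(\Lambda N)+TN^\al E(N).
\]
In the first bound we also used $\bi{u_M}{u_{\le K}}\lesssim\bi{u_M}{u_{\le\Lambda N}}$ for $K<\Lambda N$. After decreasing $\ep_0$, we deduce from \eqref{r3} and \eqref{r4} that $E(N)\le\ep_0$ implies
\begin{equation}\label{crude}
Q(N)\lesssim(1+TN^\al)E(N)^2,\qquad S(N)\lesssim(1+TN^\al)E(N).
\end{equation}

\begin{lem}\label{long}
Let $\beta,p,a>0$, and let $N$ be large in terms of these numbers. If $E_0(N)\le aN^{-\beta}$ and $T\le N^p$, then $E(N)\le CN^{-\beta}$ and $Q(N)\le CN^{-2\beta}$, where $C=C(\al,\beta,p,a)$.
\end{lem}

\begin{proof}
Fix an integer $k$ with $k\beta/4\ge2\beta+p+\al$. Suppose that $E(N)\le N^{-\beta/2}$. For $\Lambda^{-k}N\le K\le N$, \eqref{easy} gives $E(K)\lesssim N^{-\beta/2}$ and $E_0(K)\lesssim N^{-\beta}$. By \eqref{r1}, $E(K)^2\lesssim E_0(K)^2+E(K)Q(K)$. So \eqref{r4} yields
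\[
Q(\Lambda K)\lesssim N^{-2\beta}+N^{-\beta/4}Q(K).
\]
We iterate this $k$ times, starting from \eqref{crude}, and obtain $Q(N)\lesssim N^{-2\beta}$. Then $E(N)\lesssim N^{-\beta}$ by \eqref{r1}, which improves the assumption. Since $E(N)$ is continuous in $T$, the lemma follows.
\end{proof}

\begin{lem}\label{tail}
For each $k\ge1$ there is $\eta_k\in(0,\ep_0]$ such that, if $E(N_1)\le\eta_k$ and $N\ge N_1$, then
\[
\dot E(N)+Q(N)+S(N)\lesssim_k\Big(\frac{N_1}N\Big)^k(1+TN_1^\al)+\sum_{N_1\le K\le N}\Big(\frac KN\Big)^k\dot E_0(K).
\]
\end{lem}

\begin{proof}
For $\lambda\ge1$ let $X=\lambda^{-1}S+\dot E+\lambda Q$. By \eqref{r2}--\eqref{r4},
\[
X(\Lambda N)\le C\dot E_0(N)+C(\lambda^{-1}+\lambda\eta_k^{1/2})X(N).
\]
Choose $\lambda$, and then $\eta_k$, so that the last coefficient is at most $\Lambda^{-k}$. Now iterate, using \eqref{crude} and the monotonicity of $X$.
\end{proof}

We also note that, for $r>s_c$ and $N\ge1$,
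\begin{equation}\label{data}
E_0(N)\lesssim N^{-\beta}\|\phi\|_{H^r}^2,\qquad\beta=\si+2\min(r,0)>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $T\le N^{-\al}$. By \eqref{r1} and \eqref{crude}, $E(N)\le\ep_0$ implies $E(N)\lesssim E_0(N)+E(N)^2$. If $E_0(N)$ is small, continuity in $T$ gives
\begin{equation}\label{loc}
E(N)\lesssim E_0(N).
\end{equation}
This proves the first assertion of (i). The second follows by letting $N\to0$.

For (ii) let $T\ge1$. Fix a large $p$, and then $k>p+\al+4|s|+4$. Choose $N_1\sim C'T^{1/p}$ with $C'=C'(\al,s,p,a)$ large. By \eqref{data} and Lemma \ref{long}, $E(N_1)\le\eta_k$. For $N\ge N_1^2$, the first term on the right in Lemma \ref{tail} is $O(N^{(p+\al-k)/2})$. Since $2s+\si>0$, we also have $\sum_{K\ge1}K^{2s+\si}\dot E_0(K)\lesssim\|\phi\|_{H^s}^2$. Therefore
\[
\|u\|_{L^\infty H^s}^2\lesssim\|u_{\le N_1^2}\|_{L^\infty H^s}^2+\sum_{N>N_1^2}N^{2s+\si}\dot E(N)\lesssim N_1^{2\si+4|s|}+a^2 .
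\]
As $p$ is arbitrary, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $u^n=\Phi(\phi_n)$. For fixed $N$, the value of $E_0(N)$ for $\phi_n$ converges to its value for $\phi$. By \eqref{loc} there are $T>0$ and $N_1$, depending only on $\phi$, such that $E(N_1)\le\eta_1$ for all large $n$. Any $T$ is allowed if $\|\phi\|_{\dot H^{s_c}}$ is small, since then $N_1$ can be arbitrarily small. Any $T$ is also allowed if $\phi\in H^r$ with $r>s_c$, by \eqref{data} and Lemma \ref{long}. By a diagonal argument it suffices to work on one such interval $I=[0,T]$.

\emph{High frequencies.} Lemma \ref{tail} with $k=1$ and \eqref{r1} show that $\dot E(N)$, $Q(N)$, $S(N)$ and $E(N)$ tend to zero as $N\to\infty$, uniformly in $n$. So Lemma \ref{tail} applies for every $k$ after increasing $N_1$. If $s>s_c$, the sequences $(K^{2s+\si}\dot E_0(K))_{K\ge1}$ have uniformly small tails in $\ell^1$, and we take $k>2s+\si$. In all cases we obtain
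\begin{equation}\label{equi}
\lim_{N\to\infty}\sup_n\|P_{>N}u^n\|_{L^\infty H^s}=0 .
\end{equation}

\emph{Equicontinuity in time.} Take $N_*=N_1$, $\ep=\ep_0$ and one $\bd$ for all $n$. The tails of $\sum c_M^2$ and $\sum d_M$ are then small uniformly in $n$. Fix $N\ge\Lambda_0N_1$ and apply Lemma \ref{key}, rescaled to frequency $N$. We test the equation for $P_{\le N}u^n$ against functions of $x$ with spectrum in $[-2N,2N]$ and unit $L^2$ norm. In \eqref{neg} we use
\begin{equation}\label{static}
\bi{u_M}f^2\le S_M\|f\|_{L^2_xL^\infty_t}^2 .
\end{equation}
Together with \eqref{zest} this gives
\[
\|P_{\le N}(u^n(t)-u^n(t'))\|_{L^2}\le C(B,N)|t-t'|+o(1),
\]
where $o(1)\to0$ as $B\to\infty$, uniformly in $n,t,t'$. Thus the functions $P_{\le N}u^n$ are equicontinuous with values in $L^2$.

By \eqref{equi}, the sequence $u^n$ is bounded and equicontinuous in $C(I;H^s)$. By \eqref{equi} and the Arzel\`a--Ascoli theorem, a subsequence converges in $C(I;H^s_{loc})$. The limit $u$ inherits the bound and the modulus of continuity, so $u\in C(I;H^s)$.

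\emph{Strong convergence.} Now let $\phi\in H^r$ with $r>s_c/2$, so that $2\beta>\si$ in \eqref{data}. By Lemma \ref{long},
\begin{equation}\label{van}
\lim_{N\to\infty}\limsup_{n\to\infty}N^\si\big(E(N)^2+Q(N)\big)=0 .
\end{equation}
Take $N_*=K/\Lambda$ and the law with symbol $\chi(\xi_1/K)\chi(\xi_2/K)$ from the proof of \eqref{r1}. Integrating it against $1-\chi(x/y)$, we get
\[
\sup_{t\in I}\int_{|x|\ge2y}|P_{\le K}u^n|^2\lesssim\int_{|x|\ge y}|P_{\le K}\phi_n|^2+K^\si\big(E(N_*)^2+Q(N_*)\big)+\frac{C(K,T)}y .
\]
We let $n$, $y$ and $K$ tend to infinity in this order. For fixed $N<K$ we have $P_{\le N}=P_{\le N}P_{\le K}$, and $P_{\le N}$ has a Schwartz kernel. Hence
\[
\lim_{y\to\infty}\limsup_{n\to\infty}\sup_{t\in I}\int_{|x|\ge y}|P_{\le N}u^n|^2=0 .
\]
With \eqref{equi}, this shows that the subsequence converges in $C(I;H^s)$.

\emph{The equation.} Let $f$ be a test function, and use \eqref{Ueq} for $u^n$ with $N_*=N/\Lambda$. By \eqref{z2}, \eqref{z3} and \eqref{static},
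\[
\Big|\iint(LP_{\le N}u^n-F_N)\bar f\,\Big|\lesssim_fQ(N_*)^{1/2}+Q(N_*)+\big(N^\si Q(N_*)S(N)\big)^{1/2}.
\]
Let $n\to\infty$ and then $N\to\infty$. By \eqref{van}, $P_{\le N}(|u_{\le R^3N}|^2u_{\le R^3N})\to Lu$ in distributions. The outer projection can be dropped, since $P_{>N}f$ decays faster than any power of $N$. This proves \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\phi_n,\phi\in H^\infty$ with $\phi_n\to\phi$ in $H^s$. By Theorem \ref{main2}, every subsequence of $\Phi(\phi_n)$ has a further subsequence converging in $C(\R;H^s)$ to a solution $u$ of \eqref{weak}. Let $n\to\infty$ in Lemma \ref{tail}, with $N$ fixed and $k$ arbitrary. We find that $\|u_N\|_{L^\infty L^2}$ decays faster than any power of $N$ on bounded time intervals. So $u\in C(\R;H^\infty)$, and \eqref{weak} says that $u$ solves \eqref{eq}. Hence $u=\Phi(\phi)$.

Thus $\Phi$ is continuous on the dense subset $H^\infty$ of $H^s$. Its values lie in the complete metric space $C(\R;H^s)$. Let $\mathcal G$ be the set of points of $H^s$ at which the oscillation of $\Phi$ is zero. By Kuratowski's extension theorem \cite[Theorem 3.8]{ke}, $\mathcal G$ is a $G_\delta$ set containing $H^\infty$, and $\Phi$ extends continuously to it.
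\end{proof}

\section{Ill-posedness}

We use data with two frequency bumps, as in \cite{cp,ki,oh}.

\begin{proof}[Proof of Theorem \ref{ill}]
By density and a diagonal argument we may assume $\widehat\phi\in C_c^\infty$. Since $s<s_c$, there is $\gamma\in(0,1)$ with
\[
\al+2s<\gamma<\frac\al{1-2s}.
\]
For large $N$ let $A=N^\gamma$, and define $f$ by
\[
\widehat f=N^{\al/2}A^{-1}\big(1_{[N,N+A]}+1_{[2N,2N+A]}\big).
\]
Then $\|f\|_{H^s}\sim N^{s+(\al-\gamma)/2}\to0$, while $\|\widehat f\|_{L^1}\sim N^{\al/2}$ and $\|f\|_{L^2}^2\sim N^\al/A\to\infty$.

Let $u=\Phi(\phi+f)$ and $t_N=\kappa N^{-\al}$, where $\kappa$ is a small constant. Duhamel's formula in the algebra $\mathcal FL^1$ and a continuity argument give
\[
\|\widehat u(t)-\widehat f\|_{L^1}\lesssim\kappa N^{\al/2}\qquad(0\le t\le t_N)
\]
for large $N$. By conservation of mass it follows that
\[
\|\mathcal F(|u|^2u-|f|^2f)\|_{L^\infty}\lesssim\|u-f\|_{L^\infty}\big(\|u\|_{L^2}^2+\|f\|_{L^2}^2\big)\lesssim\kappa N^{3\al/2}A^{-1}.
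\]

On $[A/4,A/2]$ the Fourier transform of $\phi+f$ vanishes and $e^{-it\om}=1+O(\kappa)$. There we also have $\mathcal F(|f|^2f)\sim N^{3\al/2}A^{-1}$. So Duhamel's formula gives $|\widehat u(t_N)|\gtrsim\kappa N^{\al/2}A^{-1}$ on this interval. Therefore
\[
\|u(t_N)\|_{H^s}\gtrsim\kappa N^{(\al-\gamma(1-2s))/2}\to\infty .\qedhere
\]
\end{proof}

\end{document}
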